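# Defects in nematic shells beyond the one-constant approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Bethuel–Brezis–Hélein energy expansion for the two-dimensional Frank energy with arbitrary splay and bend constants. It holds for vector fields and line fields, in domains and on closed surfaces. We find the exact energy of a defect, show that ground states have only distinct defects of the smallest charge, and derive their renormalized energy by Γ-convergence. This energy transforms covariantly under Möbius maps, although its Euler–Lagrange equation is nonlinear. As a consequence, a nematic sphere has, for all elastic constants, exactly four defects of charge ½ forming an isosceles tetrahedron. The tetrahedron becomes regular as the anisotropy vanishes and flattens onto a great circle as it diverges.

## 1. Introduction

A director field $n$ on a surface has Frank energy $\frac12\int F(n)$, where
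$$F(n)=K_1(\operatorname{div}n)^2+K_3(\operatorname{curl}n)^2,\qquad K_1,K_3>0 .$$
Topology forces defects. One wants to know how many there are, what they cost and where they sit. Real materials have $K_1\ne K_3$, but the rigorous theory is largely confined to $K_1=K_3$, where the angle of $n$ solves a linear equation.

### 1.1 Previous results

**Equal constants.** The planar theory is due to Bethuel, Brezis and Hélein [BBH]. On closed surfaces the renormalized energy was derived by Canevari and Segatti [CS] for a lattice model, and by Ignat and Jerrard [IJ] for Ginzburg–Landau models. On the sphere, Lubensky and Prost [LP] found four ½-defects forming a regular tetrahedron. This is the basis of Nelson's proposal for tetravalent colloids [N].

**Unequal constants in planar domains.** Colbert-Kelly and Phillips [CKP] treated vector fields of positive degree, where a vortex can be pure splay or pure bend. For negative degree, the best results I know are those of Golovaty, Mironescu and Sternberg [GMS]:

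- The minimal energy is $c\log\frac1\varepsilon+o(\log\frac1\varepsilon)$, with a non-explicit constant $c$.
- For small anisotropy, the vortices have degree $-1$ and are at mutual distance at least $\varepsilon^\alpha$, for any $\alpha\in(0,1)$.
- For small anisotropy, there is an entire local minimizer of degree $-1$.

Equivariant entire solutions for small anisotropy were constructed in [KLS].

**A single defect.** Dzyaloshinskii [D] found the homogeneous equilibria of each charge. Contreras and Lamy [CL] proved their uniqueness and linear stability for integer charges $d\neq1$. Their preprint also asserts that, for small nonzero anisotropy and $d\notin\{0,1,2\}$, these equilibria fail to minimize in thick annuli. Theorem 1 contradicts that assertion. Its proof rests on the algebraic identity (2.2), which can be checked directly.

**Shells with unequal constants.** Shin, Bowick and Xing [SBX] predicted that the four defects move from a tetrahedron to a great circle as the anisotropy grows; see also the simulations in [DSO]. I know of no rigorous result on this question.

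### 1.2 Setting

Let $M$ be a smooth compact connected oriented Riemannian surface. Fix $p=1$ (vector fields) or $p=2$ (line fields). We consider sections $u$ of the complex line bundle $TM^{\otimes p}$, with its Levi-Civita connection $D$.

In an oriented orthonormal frame, a unit section is $u=e^{ip\theta}$, where $\theta$ is the angle of $n$. We identify $n$ with $u$. The *charge* of a defect is the winding number of $u$ divided by $p$. Put
$$K_-=\min(K_1,K_3),\qquad \bar K=\tfrac12(K_1+K_3),\qquad \kappa=\tfrac12(K_1-K_3).$$

As in [IJ, GMS], we regularize the cores by a Ginzburg–Landau potential:
$$E_\varepsilon(u)=\int_M e_\varepsilon,\qquad e_\varepsilon=\tfrac12 f(u,Du)+\frac{(1-|u|^2)^2}{4\varepsilon^2}.$$

For $p=1$ we take
$$f=K_-|Du|^2+(K_1-K_-)(\operatorname{div}u)^2+(K_3-K_-)(\operatorname{curl}u)^2 .$$
In the plane this is the density of [CKP, GMS], up to a null Lagrangian.

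For $p=2$ we allow any smooth frame-independent $f(u,\xi)$ that is quadratic in $\xi$, satisfies $c|\xi|^2\le f\le C|\xi|^2$, and equals $F$ on unit sections. An example is the Landau–de Gennes density with a saturated cubic term,
$$f=\frac14\sum_{j,k}\Big(\bar K\delta_{jk}-\frac{2\kappa\,u_{jk}}{1+|u|^2}\Big)\langle D_ju,D_ku\rangle,\qquad (u_{jk})=\begin{pmatrix}\operatorname{Re}u&\operatorname{Im}u\\ \operatorname{Im}u&-\operatorname{Re}u\end{pmatrix}.$$

If $\partial M\neq\emptyset$, we prescribe a smooth unit boundary datum. *Admissible* sections are $H^1$ sections with this datum, and $E_\varepsilon=+\infty$ on other sections.

Write the signed number of zeros of a generic admissible section as $\pm N$, and assume $N\ge1$. This number is $p\chi(M)$ for closed $M$, and the degree of the datum for planar $M$. The *elementary charge* is $q=\pm1/p$, with the same sign.

### 1.3 Results

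Let $A(\psi)=K_1\cos^2\psi+K_3\sin^2\psi$, and let $\langle\cdot\rangle$ denote the mean over $\psi\in[0,\pi]$. For $d\in\frac12\mathbb Z$ define
$$\Theta(d)=2\bar K(d-1)+\max_{\lambda\le K_-}\Big\{\lambda+2|d-1|\,\big\langle\sqrt{A(A-\lambda)}\big\rangle\Big\}.\tag{1.1}$$
If $K_1=K_3$, then $\Theta(d)=K_1d^2$. All statements below hold for all $K_1,K_3>0$.

**Theorem 1 (energy of a defect).** *Every $H^1$ line field of charge $d$ on a planar annulus $r<|y|<R$ satisfies*
$$\tfrac12\int F\ge\pi\Theta(d)\log\frac Rr-C(K_1,K_3,d).$$
*Each homogeneous field of charge $d$, as defined in §2.1, has energy exactly $\pi\Theta(d)\log(R/r)$ and is the unique minimizer for its boundary values.*

For a unit field that is $H^1$ away from defects $a_i$ of charges $d_i$, define
$$\mathbb W(n)=\lim_{r\to0}\Big(\frac12\int_{M\setminus\bigcup B_r(a_i)}F(n)-\pi\sum_i\Theta(d_i)\log\frac1r\Big).$$
The limit exists in $(-\infty,+\infty]$ by Lemma 6. Let $\mathcal V$ be the set of such fields that satisfy the boundary condition and have exactly $N$ distinct interior defects, all of charge $q$.

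**Theorem 2 (renormalized energy).** *There is a constant $\gamma=\gamma(f,q)\in\mathbb R$ such that, as $\varepsilon\to0$:*

1. *If $E_\varepsilon(u_\varepsilon)\le\pi N\Theta(q)\log\frac1\varepsilon+C$, a subsequence converges to some $n\in\mathcal V$, strongly in $L^2$ and weakly in $H^1$ away from the defects.*
2. *The functionals $E_\varepsilon-\pi N\Theta(q)\log\frac1\varepsilon$ Γ-converge in $L^2$ to $\mathbb W+N\gamma$ on $\mathcal V$, and to $+\infty$ elsewhere.*

*Consequently, limits of minimizers minimize $\mathbb W$ on $\mathcal V$, and*
$$\min E_\varepsilon=\pi N\Theta(q)\log\frac1\varepsilon+\min_{\mathcal V}\mathbb W+N\gamma+o(1).$$

A term $\int V(x,u)$, with $V$ continuous and $|V|\le C(1+|u|^2)$, is continuous in $L^2$ and simply adds to the limit. This covers the extrinsic curvature term of [CS].

**Corollary 3 (entire vortex).** *For $p=1$ there is a map $U:\mathbb R^2\to\mathbb R^2$ of degree $-1$ at infinity that minimizes $E_1$ under compactly supported perturbations. It satisfies $\int(1-|U|^2)^2<\infty$ and $E_1(U;B_R)=\pi\Theta(-1)\log R+O(1)$.*

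Next let $m=n^\perp$, $S=n\otimes n-m\otimes m$ and $\Delta(d)=2\bar Kd-\Theta(d)$.

**Theorem 4 (conformal law).** *Let $(M,h)$ be closed, with Gauss curvature $G$, and let $\sigma$ be smooth. If $\mathbb W_h(n)<\infty$, then the same direction field satisfies*
$$\mathbb W_{e^{2\sigma}h}(n)=\mathbb W_h(n)-\pi\sum_i\Delta(d_i)\sigma(a_i)+\frac{\bar K}2\int(|\nabla\sigma|^2+2G\sigma)-\frac\kappa2\int S:(\nabla^2\sigma-d\sigma\otimes d\sigma).$$
*In particular, for every Möbius map $\Phi$ of the unit sphere,*
$$\mathbb W(\Phi_*n)=\mathbb W(n)-\pi\sum_i\Delta(d_i)\log|\Phi'(a_i)|.\tag{1.2}$$

For $\kappa=0$ this is the known coupling of defects to curvature [VT]. Anisotropy changes the coupling constant, and it couples the director to the Schwarzian tensor of [OS].

**Theorem 5 (the sphere).** *Let $M$ be the unit sphere and let $n$ minimize $\mathbb W$ on $\mathcal V$. Put $K=\max(K_1/K_3,K_3/K_1)$.*

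1. *If $p=1$, the two defects are antipodal. If $p=2$, then in suitable orthonormal coordinates the four defects are*
$$(b_1,b_2,b_3),\quad(b_1,-b_2,-b_3),\quad(-b_1,b_2,-b_3),\quad(-b_1,-b_2,b_3),\tag{1.3}$$
*with $b_1\ge b_2\ge b_3\ge0$. They thus form a possibly flat tetrahedron with equal opposite edges.*
2. *For $p=2$ and $K\ge2$, one has $b_3\le C\sqrt{(\log K)/K}$ with an absolute constant $C$. Hence the defects approach a great circle as $K\to\infty$.*
3. *For $p=2$ and $K\to1$, the tetrahedron tends to the regular one.*

I do not determine the $b_j$ at intermediate $K$, nor the limiting ratio $b_1/b_2$ as $K\to\infty$.

**Methods.** Theorem 1 is a calibration by a field of extremals, in the sense of Weierstrass. The calibration loses a constant on each annulus, so it cannot be inserted directly into the ball construction of Sandier [S] and Jerrard [J], which uses unboundedly many annuli. We first reduce to $N$ points, using a minimal matching in the spirit of [BCL]. The final Γ-convergence step follows the scheme of [AP, CS].

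We use freely that smooth unit sections are dense among $H^1$ unit sections [SU]. Hence the latter have local $H^1$ angles and well-defined charges, and satisfy the Poincaré–Hopf formula.

## 2. A single defect

### 2.1 The calibration

Write $y=e^{t+i\varphi}$ and $\theta=\varphi+\psi$. A field has charge $d$ when
$$\psi(t,\varphi+2\pi)=\psi(t,\varphi)+2\pi(d-1).\tag{2.1}$$
Since $\operatorname{div}n=m\cdot\nabla\theta$ and $\operatorname{curl}n=n\cdot\nabla\theta$, we have $F\,dy=Q_\psi(\theta_t,\theta_\varphi)\,dt\,d\varphi$, where
$$\begin{aligned}Q_\psi(\alpha,\beta)&=K_1(\beta\cos\psi-\alpha\sin\psi)^2+K_3(\alpha\cos\psi+\beta\sin\psi)^2\\&=(2\bar K-A)\alpha^2+A'\alpha\beta+A\beta^2 .\end{aligned}$$

Fix $d$, and let $\lambda$ be the maximizer in (1.1). For $d=1$ it is $K_-$. For $d\ne1$ it is the unique $\lambda<K_-$ with
$$|d-1|\,\big\langle\sqrt{A/(A-\lambda)}\big\rangle=1.$$
Indeed, this mean increases from $0$ to $\infty$ on $(-\infty,K_-)$. Set
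$$v(\psi)=\mp\sqrt{1-\lambda/A(\psi)},$$
with the upper sign for $d\le1$ and the lower sign for $d>1$.

A *homogeneous field of charge $d$* is one with $\psi=\psi(\varphi)$ satisfying (2.1) and $\psi'=v(\psi)$.

- For $d\neq1$, every solution of this equation moves through $\pi$ in time $\pi\langle1/|v|\rangle=\pi/|d-1|$, and so satisfies (2.1). These fields are rotations of one another.
- For $d=1$, they are given by the constants $\psi$ with $A(\psi)=K_-$.

For an arbitrary field, define the *excess*
$$X=Q_\psi(\psi_t,\psi_\varphi-v(\psi))\ \ge\ K_-\big(\psi_t^2+(\psi_\varphi-v(\psi))^2\big).$$
Write $\theta_\varphi=(\psi_\varphi-v)+(1+v)$, expand, and use $A(1-v^2)=\lambda$. This gives
$$\boxed{\,Q_\psi(\theta_t,\theta_\varphi)=X+\lambda+2A(1+v)\,\psi_\varphi+A'(1+v)\,\psi_t\,}\tag{2.2}$$

Put $\tau=2\langle A(1+v)\rangle$, so that $\Theta(d)=\lambda+(d-1)\tau$. Define
$$P_1(\psi)=\int_{K_-}^{A(\psi)}\big(1\mp\sqrt{1-\lambda/s}\big)\,ds,\qquad P_2(\psi)=\int_0^\psi\big(2A(1+v)-\tau\big).$$
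Both functions are $C^1$ and $\pi$-periodic, and (2.2) becomes
$$Q_\psi(\theta_t,\theta_\varphi)=X+(\lambda-\tau)+\tau\theta_\varphi+\partial_tP_1(\psi)+\partial_\varphi P_2(\psi).\tag{2.3}$$

**Proof of Theorem 1.** For a field of charge $d$, integrating (2.3) gives
$$\frac12\int F=\pi\Theta(d)\log\frac Rr+\frac12\iint X+\frac12\Big[\int_0^{2\pi}P_1(\psi)\,d\varphi\Big]_{t=\log r}^{t=\log R}.\tag{2.4}$$
The last term is bounded, and by periodicity it does not depend on the choice of lifting.

The integral $\int_0^{2\pi}P_1(\psi)\,d\varphi$ has the same value for all homogeneous fields of charge $d$. So the last term of (2.4) vanishes for homogeneous boundary values. Finally, $X\equiv0$ exactly for homogeneous fields. ∎

### 2.2 Curved annuli

Near a point of $M$ we always use normal coordinates $y$ and the radially parallel frame. Let $e^0_\varepsilon$ be the flat energy density in these coordinates. The metric is Euclidean up to $O(|y|^2)$ and the connection form is $O(|y|)$. Hence
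$$|e_\varepsilon\,d\mathrm{vol}-e^0_\varepsilon\,dy|\le C|y|(1+e^0_\varepsilon)\,dy.\tag{2.5}$$
For unit fields, similarly,
$$F\,d\mathrm{vol}=(Q_\psi+\mathrm{Err})\,dt\,d\varphi,\qquad|\mathrm{Err}|\le C_M\bar Ke^t(1+\theta_t^2+\theta_\varphi^2).\tag{2.6}$$

**Lemma 6.** *Let $n$ be a unit field of charge $d$ that is $H^1$ on $B_R(a)\setminus B_r(a)$ for every $r>0$, with $R$ small. Then*
$$\frac12\int_{B_R\setminus B_r}F-\pi\Theta(d)\log\frac Rr$$
*has a limit in $(-\infty,+\infty]$ as $r\to0$. The limit is finite if and only if $\iint X<\infty$. In that case the $H^1(\{1<|y|<2\})$-distance from $n(r\,\cdot)$ to the homogeneous fields tends to $0$.*

*Proof.* We have $|\mathrm{Err}|\le Ce^t(1+X)$. If $\iint X=\infty$, then (2.4) shows that the limit is $+\infty$.

Otherwise Err is integrable. Take any sequence $t_j\to-\infty$. The translates $\psi(t_j+\cdot,\cdot)$ have bounded Dirichlet energy on $(0,\log2)\times(0,2\pi)$. After subtracting multiples of $2\pi$, a subsequence converges in $L^2$ to some $\psi_\infty$.

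Their excess tends to zero, so their gradients converge strongly to $(0,v(\psi_\infty))$. Thus $\psi_\infty$ is homogeneous, which proves the last assertion. By continuity of traces, the boundary term in (2.4) converges too. ∎

### 2.3 Calibrating sections of variable modulus

From now on $\Theta=\Theta(q)\geq K_-q^2$, and $\lambda,v,\tau,P_j$ refer to $d=q$. Note that $\lambda\ne0$, because $\lambda=0$ would force $|q-1|=1$. In particular $1+v$ never vanishes.

For $q\ne1$ put
$$g=\tau-\lambda=\big\langle(\sqrt A-\sqrt{A-\lambda})^2\big\rangle>0,\qquad\text{so that}\qquad q\tau=\Theta+g.$$
For $q=1$ put $g=K_-$.

For a complex function $u$, let
$$k(s)=\frac{\operatorname{sign}q}{2\pi}\int_0^{2\pi}(u\times\partial_\varphi u)(se^{i\varphi})\,d\varphi,\qquad z\times z'=\operatorname{Im}(\bar zz').$$

**Lemma 7.** *There are constants $C_*,C$ such that every $u\in H^1$ on a planar annulus $r<|y|<R$ satisfies*
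$$\frac12\int f(u,\nabla u)\ge\pi\int_r^R\big((\Theta+g)k(s)-g\big)\frac{ds}s-C_*-C\int\big|1-|u|^2\big|\Big(\frac{|\nabla u|}{|y|}+\frac1{|y|^2}\Big).$$

*Proof.* Put $w=e^{-ip\varphi}u$ and $\xi=(w_t,\,w_\varphi+ipw)$. Frame independence gives $|y|^2f(u,\nabla u)=f(w,\xi)$. Also $w\times\xi_2=u\times\partial_\varphi u$.

If $q=1$, then $f\ge K_-|\xi_2|^2\ge K_-(2\,w\times\xi_2-|w|^2)$, which is enough.

Let $q\neq1$, so that $v$ is smooth. Choose $Z\in C_c^\infty(\mathbb C;\mathbb C^2)$ with
$$Z(e^{ip\psi})=\big(0,\ ipe^{ip\psi}(1+v(\psi))\big).$$
Regard $P_1,P_2$ as functions of $e^{ip\psi}$, and extend them to $\tilde P_j\in C_c^\infty(\mathbb C)$. Consider two affine functions of $\xi$:
$$\ell(w,\xi)=f(w,\xi)-f(w,\xi-Z(w)),$$
$$\tilde\ell(w,\xi)=d\tilde P_1(w)[\xi_1]+d\tilde P_2(w)[\xi_2-ipw]+(\operatorname{sign}q)(\Theta+g)\,w\times\xi_2-g .$$

By (2.3), they agree when $|w|=1$ and $\xi_1,\xi_2$ are tangent to the unit circle at $w$. Choose the normal derivatives of $\tilde P_1,\tilde P_2$ on the circle so that the coefficients of the normal components of $\xi_1,\xi_2$ agree too. Then $\ell=\tilde\ell$ whenever $|w|=1$.

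All coefficients of $\ell$ and $\tilde\ell$ are globally Lipschitz in $w$. Therefore
$$f\ge\ell\ge\tilde\ell-C\big|1-|w|^2\big|(1+|\xi|).$$
Integrate in $(t,\varphi)$. The term $\partial_\varphi\tilde P_2(w)$ contributes zero, and $\partial_t\tilde P_1(w)$ contributes a bounded amount. ∎

Applying the lemma to a homogeneous field of charge $kq$ and letting $R/r\to\infty$ gives
$$\Theta(kq)\ge k\Theta+(k-1)g\qquad(k\ge1).\tag{2.7}$$

## 3. The sharp lower bound

If $\partial M\ne\emptyset$, extend $M$ by a collar to a surface $M'$, and extend all admissible sections by one fixed smooth unit section. This adds a constant to the energy. Otherwise put $M'=M$.

Fix $R_0$ so small that balls of radius $10R_0$ centred within distance $R_0$ of $M$ are small normal coordinate balls in $M'$.

**Proposition 8.** *There are constants $C$, $\varepsilon_0$ and $\Lambda>\pi\Theta\log16$ with the following property. For $\varepsilon<\varepsilon_0$ and every admissible $u$, there are marked points $x_1,\dots,x_N\in M$, not necessarily distinct, such that whenever $\varepsilon\le r\le R\le R_0$ and $\bar B_r(x)$ contains at least $l\ge1$ of them:*

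(a) $\displaystyle E_\varepsilon\big(u;B_R(x)\setminus B_r(x)\big)\ge\pi\big(l\Theta+(l-1)g\big)\log\frac Rr-C.$

(b) *If $r\ge C\varepsilon$ and $E_\varepsilon(u;B_{8r}(x)\setminus B_{r/2}(x))<\Lambda$, then, in coordinates centred at $x$,*
$$\int_r^{2r}k(s)\frac{ds}s\ge l\log2-C\sqrt{\varepsilon/r}.$$

*Proof.* We may assume that $u$ is smooth in $M$ with nondegenerate zeros. Indeed, such sections are dense, and the conclusions pass to $H^1$ limits: take limits of the marked points and enlarge $r$ slightly.

Count zeros and winding numbers with the sign of $q$, so that the total is $+N$. Fix
$$\Lambda=16\big(\pi N(\Theta+g)\log2+C_*\big).$$

On a circle of radius $s\in[\varepsilon,10R_0]$ we have
$$\begin{aligned}\int_{\partial B_s}e_\varepsilon&\ge c/\varepsilon&&\text{if }\min|u|<\tfrac12,\\ \int_{\partial B_s}e_\varepsilon&\ge c/s&&\text{if }|u|\ge\tfrac12\text{ and the winding number is nonzero.}\end{aligned}\tag{3.1}$$
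The second bound is Cauchy–Schwarz. For the first, either $|u|\le\frac34$ on the whole circle and the potential suffices, or $|u|$ crosses $[\frac12,\frac34]$ and we use $e_\varepsilon\ge c\varepsilon^{-1}\big|1-|u|^2\big|\,\big|\nabla|u|\big|$.

*Step 1: charges.* In each component $O$ of $\{|u|<\frac12\}$ whose signed number of zeros $k_O$ is nonzero, pick a point $y_O$. Let $Y$ be the finite set of these points, and let $\nu_0=\sum k_O\delta_{y_O}$. If $|u|\ge\frac12$ on $\partial B$, the winding number there is $\nu_0(B)$.

We claim that
$$E_\varepsilon(u;B_{2\varepsilon}(y))\ge c\qquad\text{for }y\in Y.\tag{3.2}$$
If $O\subset B_{2\varepsilon}(y)$, then $u(O)$ covers $\{|z|<\frac12\}$ by degree theory, and the area formula gives (3.2). Otherwise every circle about $y$ with radius in $(\varepsilon,2\varepsilon)$ meets $O$, and (3.1) applies.

Consequently, the points of $Y$ whose $2\varepsilon$-balls lie in a given set of energy less than $\Lambda$ can be covered by $\Lambda/c$ balls of radius $4\varepsilon$.

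*Step 2: removing neutral clusters.* Let $L\ge8$ be a large constant. Call $y\in Y$ *light* if $E_\varepsilon(u;B_{L\varepsilon}(y))<\Lambda$. For light $y$ we seek $s\in[\varepsilon,L\varepsilon/4]$ such that:

- on $\partial B_s(y)$, we have $|u|\ge\frac12$ and winding number zero;
- no point of $Y$ has distance in $[s,3s]$ from $y$.

Measure sets of radii by $ds/s$. By (3.1), the first condition fails on a set of measure at most $\Lambda/c$. For the second, each covering ball from Step 1 excludes a set of measure at most $\log11$. So a suitable $s$ exists once $L=L(\Lambda)$ is large.

The cluster $Y\cap B_s(y)$ has total charge zero and diameter at most $L\varepsilon/2$. By the second condition, if two clusters meet, the one with smaller $s$ is contained in the other. The maximal clusters are therefore disjoint.

Delete them from $\nu_0$, and call the remainder $\nu$. Then $\nu$ has total charge $N$ and no light atom. Moreover, $\nu(B)=\nu_0(B)$ whenever $\operatorname{dist}(\partial B,Y)>L\varepsilon$.

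*Step 3: the marked points.* Split $\nu$ into unit charges. Match each negative charge to a different positive charge so that the total distance is minimal. The $N$ unmatched positive charges are the marked points.

Suppose that $\bar B_r(x)$ contains at least $l\ge1$ marked points, and that no atom of $\nu$ has distance in $[r,4r]$ from $x$. A negative charge in $B_r(x)$ cannot have its partner outside $B_r(x)$: that partner would be farther than $3r$, while a marked point is within $2r$. Hence
$$\nu(B_r(x))\ge l.\tag{3.3}$$

*Step 4: proof of (b).* Let $r\ge4L\varepsilon$ and assume the energy bound in (b). An atom at distance in $[r,4r]$ from $x$ would be light. So there is none, and (3.3) holds.

Call $s\in[r,2r]$ *exceptional* if $\partial B_s(x)$ meets $\{|u|<\frac12\}$ or passes within $L\varepsilon$ of $Y$. By (3.1) and Step 1, the exceptional radii have Lebesgue measure at most $C\varepsilon$.

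For the other radii the winding number is at least $l$. Since $u\times du=|u|^2d(\arg u)$, they satisfy
$$k(s)\ge l-C\int_{\partial B_s}\big|1-|u|^2\big||\nabla u|.$$
For exceptional radii we use $|k(s)|\le C\int_{\partial B_s}\big(1+\big|1-|u|^2\big|\big)|\nabla u|$.

By Cauchy–Schwarz, the integral of $|\nabla u|$ over the union of the exceptional circles is at most $C\sqrt{\varepsilon r}$. Likewise,
$$\int_{B_{2r}\setminus B_r}\big|1-|u|^2\big|\Big(\frac{|\nabla u|}r+\frac1{r^2}\Big)\le\frac{C\varepsilon}r.\tag{3.4}$$
Integrating against $ds/s$ proves (b).

*Step 5: proof of (a).* Put $r_j=2^jr$ and $J=\lfloor\log_2(R/r)\rfloor$, and consider the indices $0\le j<J$.

- Call $j$ *heavy* if $B_{r_{j+1}}\setminus B_{r_j}$ has energy at least $\Lambda/4$.
- Call $j$ *good* if $r_j\ge4L\varepsilon$ and $j-1,\dots,j+2$ are all in range and not heavy.

If $H$ indices are heavy, at most $4H+C$ are not good. The good indices therefore form at most $4H+C$ runs of consecutive integers.

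Apply Lemma 7 once to each run. By (b), (3.4) and (2.5), a good index contributes an error at most $C(\sqrt{\varepsilon/r_j}+r_j)$, and these errors have bounded sum. Heavy annuli are disjoint from the runs. With $b=\pi(l\Theta+(l-1)g)\log2$, we obtain
$$E_\varepsilon(u;B_R\setminus B_r)\ge b(J-4H)-4C_*H+\tfrac14\Lambda H-C\ge bJ-C,$$
by the choice of $\Lambda$. ∎

**Growing $N$ balls.** Take $N$ points with minimal mutual distance $\delta\geq0$, and let $r<\rho\le R_0/N$. At time $s=r$, start with the closed balls of radius $r$ about the points, each of weight $1$. A ball of weight $l$ keeps its centre and has radius $ls$ at time $s$. When two balls meet, replace them by a ball containing both, whose radius and weight are the sums.

Up to time $\rho$, this process sweeps out at most $2N-1$ disjoint annuli. A ball of weight $l$ contains the closed $s$-balls about its $l$ points, so at most $N-1$ balls remain once $s\ge\delta$. Therefore
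$$\sum_{\text{annuli}}\big(l\Theta+(l-1)g\big)\log\frac{\text{outer radius}}{\text{inner radius}}\ \ge\ N\Theta\log\frac\rho r+g\log_+\frac{\rho}{\max(r,\delta)}.\tag{3.5}$$

## 4. Proof of Theorem 2 and Corollary 3

**The core energy.** Let $\zeta$ be a homogeneous unit section of charge $q$ in the plane. Set
$$I(T)=\min\{E_1(u;B_T):u=\zeta\text{ on }\partial B_T\}.$$
This does not depend on $\zeta$. For $q\ne1$, the choices differ by rotations of the plane. For $q=1$, they differ by a constant unit factor that leaves $f$ invariant.

Extending competitors by $\zeta$ shows that $I(T)-\pi\Theta\log T$ is nonincreasing. Proposition 8(a), applied on the unit disc with $\varepsilon=1/T$, bounds it below. Let $\gamma$ be its limit.

**Compactness.** Suppose $E_\varepsilon(u_\varepsilon)\le\pi N\Theta\log\frac1\varepsilon+C$, and let $x_i^\varepsilon$ be the marked points. By Proposition 8(a) and (3.5) with $r=\varepsilon$, their mutual distances are bounded below. So the balls $B_{\rho_0}(x_i^\varepsilon)$ are disjoint for some fixed $\rho_0$.

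Subtract from the total energy the lower bounds (a) on the complementary annuli. For $\varepsilon\le r\le R\le\rho_0$, this gives
$$\begin{gathered}E_\varepsilon\Big(u_\varepsilon;M'\setminus\bigcup B_r(x^\varepsilon_i)\Big)\le\pi N\Theta\log\frac1r+C,\\ E_\varepsilon\big(u_\varepsilon;B_R(x^\varepsilon_i)\setminus B_r(x^\varepsilon_i)\big)\le\pi\Theta\log\frac Rr+C,\qquad E_\varepsilon\big(u_\varepsilon;B_\varepsilon(x^\varepsilon_i)\big)\le C.\end{gathered}\tag{4.1}$$

Along a subsequence, $x_i^\varepsilon\to a_i$, where the $a_i\in M$ are distinct. Also $u_\varepsilon$ converges to a unit section $u$, with director $n$, weakly in $H^1$ away from the $a_i$. The uniform $L^4$ bound gives strong convergence in $L^2(M)$.

Passing to a further subsequence, we may assume that, away from the $a_i$,
$$\tfrac12f(u_\varepsilon,Du_\varepsilon-Du)+\frac{(1-|u_\varepsilon|^2)^2}{4\varepsilon^2}\rightharpoonup\mu\ge0$$
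as measures. Expand $f(u_\varepsilon,\cdot)$ about $Du$. Its coefficients are bounded and converge almost everywhere, so the cross term tends weakly to zero. Thus $e_\varepsilon\rightharpoonup\frac12F(n)+\mu$, and (4.1) gives
$$\big(\tfrac12F(n)+\mu\big)\Big(M'\setminus\bigcup\bar B_r(a_i)\Big)\le\pi N\Theta\log\frac1r+C.\tag{4.2}$$

Let $k_iq$ be the charge of $n$ at $a_i$. Poincaré–Hopf gives $\sum k_i=N$. Lemma 6 and (4.2) then give $\sum\Theta(k_iq)\le\sum k_i\Theta$.

By (2.7) and $\Theta(\cdot)\ge0$, we have $\Theta(kq)\ge k\Theta$ for all integers $k$, strictly unless $k\in\{0,1\}$. So each $k_i$ is $0$ or $1$, and therefore all equal $1$. It follows from (4.2) and Lemma 6 that $\mu$ has finite mass and that the excess is integrable near each $a_i$.

Suppose $a_i\in\partial M$. On a fixed fraction of each small circle about $a_i$, the field is the smooth extension, so $\theta_\varphi=O(e^t)$ there. On this fraction,
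$$X\ge K_-\big(\theta_\varphi-(1+v)\big)^2\ge c>0,$$
which contradicts integrability. Hence $n\in\mathcal V$ and $\mathbb W(n)<\infty$.

**Lower bound.** It suffices to treat a subsequence as above that realizes the liminf. Fix a small $\eta>0$. For all small $r$:

- $\mu(\bar B_{3r}(a_i)\setminus\{a_i\})<\eta^2$;
- by Lemma 6, $u(r\,\cdot)$ is $\eta$-close in $H^1(\{1<|y|<2\})$ to a homogeneous section $\zeta_i$.

Hence, for small $\varepsilon$ and in coordinates centred at $x_i^\varepsilon$,
$$\int_{r<|y|<2r}|\nabla(u_\varepsilon-\zeta_i)|^2+\frac{|u_\varepsilon-\zeta_i|^2}{r^2}+\frac{(1-|u_\varepsilon|^2)^2}{\varepsilon^2}\le C\eta^2 .$$
Choose a circle of radius $\rho=\rho_i^\varepsilon\in(r,2r)$ on which this integrand has integral at most $C\eta^2/r$. On this circle $u_\varepsilon=(1+\alpha)e^{i\beta}\zeta_i$, where $\alpha,\beta$ are real functions of $\varphi$ with $H^1$ norm $O(\eta)$.

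Extend to $\rho<|y|<2\rho$ by
$$(1+\chi\alpha)e^{i\chi\beta}\zeta_i,\qquad\chi=2-|y|/\rho .$$
The extension has flat energy at most $\pi\Theta\log2+C\eta$. Together with $u_\varepsilon|_{B_\rho}$, it rescales to a competitor for $I(2\rho/\varepsilon)$.

The error (2.5) in $B_\rho$ is $O(r)$, by summing (4.1) over dyadic annuli. Thus
$$E_\varepsilon\big(u_\varepsilon;B_\rho(x_i^\varepsilon)\big)\ge\pi\Theta\log\frac\rho\varepsilon+\gamma-C(\eta+r).$$

Take a subsequence with $\rho_i^\varepsilon\to\rho_i$, and add the energy outside the balls:
$$\liminf\Big(E_\varepsilon(u_\varepsilon)-\pi N\Theta\log\frac1\varepsilon\Big)\ge\frac12\int_{M\setminus\bigcup B_{\rho_i}(a_i)}F(n)-\pi\Theta\sum_i\log\frac1{\rho_i}+N\gamma-C(\eta+r).$$
Let $r\to0$ and then $\eta\to0$. By Lemma 6, the right side tends to $\mathbb W(n)+N\gamma$.

**Upper bound.** Let $n\in\mathcal V$ with $\mathbb W(n)<\infty$. By Lemma 6 and Fubini, there are radii $\rho_i<\eta$ on which the trace of $n$ is $\eta$-close in $H^1(S^1)$ to a homogeneous $\zeta_i$.

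Interpolate the angle linearly on $B_{\rho_i}\setminus B_{\rho_i/2}$, and use $\zeta_i$ in $B_{\rho_i/2}$. The new field $n_\eta$ is homogeneous near its defects. By (2.6) and Lemma 6,
$$\mathbb W(n_\eta)\to\mathbb W(n)\qquad(\eta\to0).\tag{4.3}$$

In each $B_{T\varepsilon}(a_i)$, replace $n_\eta$ by the rescaled minimizer for $I(T)$. The resulting section has energy
$$\pi N\Theta\log\frac1\varepsilon+\mathbb W(n_\eta)+N\big(I(T)-\pi\Theta\log T\big)+o(1).$$
A diagonal sequence with $T\to\infty$ and $\eta\to0$ is a recovery sequence.

Minimizers of $E_\varepsilon$ exist by the direct method. The remaining assertions follow from Γ-convergence and compactness. ∎

**Proof of Corollary 3.** Let $u_\varepsilon$ be a minimizer on the unit disc with datum $\bar z$. Put $U_\varepsilon(y)=u_\varepsilon(x_1^\varepsilon+\varepsilon y)$. The domains exhaust the plane, because $x_1^\varepsilon$ stays away from the boundary.

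Proposition 8 with parameter $2\varepsilon$ gives $E_{2\varepsilon}(u_\varepsilon)\ge\pi\Theta\log\frac1\varepsilon-C$. Subtracting this from the upper bound for $E_\varepsilon(u_\varepsilon)$ yields $\int(1-|U_\varepsilon|^2)^2\le C$.

By (4.1), the energy of $U_\varepsilon$ in unit discs is uniformly bounded. The Euler–Lagrange system is strongly elliptic with constant coefficients and right side $(1-|U_\varepsilon|^2)U_\varepsilon$. The embedding $H^1\subset L^{12}$ and interior $W^{2,4}$ estimates therefore give uniform $C^{1,1/2}$ bounds.

A subsequence converges in $C^1_{\rm loc}$ to a Lipschitz local minimizer $U$ with finite potential energy. Hence $|U|\to1$ at infinity, and $U$ has some degree $-k_0$ there. The asserted energy growth follows from Proposition 8(a) and (4.1).

Since $\Lambda>\pi\Theta\log16$, there are arbitrarily large $r$ with $E_1(U;B_{8r}\setminus B_{r/2})<\Lambda$. Passing to the limit in Proposition 8(b), and using (3.4), gives $k_0\ge1$. Lemma 7 then gives
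$$E_1(U;B_R)\ge\pi\big(k_0\Theta+(k_0-1)g\big)\log R-C,$$
so $k_0=1$. ∎

## 5. Proof of Theorem 4

By Lemma 6, the energy of $n$ on dyadic annuli about each defect is bounded. Hence $Dn\in L^1$ and $S\in W^{1,1}(M)$.

Put $Y=n\operatorname{div}n+m\operatorname{div}m$. In the sense of distributions,
$$\operatorname{div}Y=2\pi\sum d_i\delta_{a_i}-G,\qquad\operatorname{div}S=2(n\operatorname{div}n-m\operatorname{div}m).\tag{5.1}$$
The first identity is the structure equation for the connection form of $n$, which is $Y$ rotated by a right angle. It is proved in [CS, §4.4], and that local proof also applies to line fields. The second follows from $\nabla_nn=-m\operatorname{div}m$ and $\nabla_mm=-n\operatorname{div}n$.

In the metric $e^{2\sigma}h$, the unit field $e^{-\sigma}n$ has divergence $e^{-\sigma}(\operatorname{div}n+\partial_n\sigma)$, and likewise for $m$. Since $\operatorname{curl}n=-\operatorname{div}m$, the new Frank density per unit $h$-area is
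$$F(n)+\bar K\big(2Y\cdot\nabla\sigma+|\nabla\sigma|^2\big)+\kappa\big(\operatorname{div}S\cdot\nabla\sigma+S:d\sigma\otimes d\sigma\big).$$
The added terms are integrable on $M$, and we integrate them by parts using (5.1).

A new geodesic ball of radius $r$ about $a_i$ lies between the old balls of radii $re^{-\sigma(a_i)}(1\pm Cr)$. Changing the excised balls therefore adds $\pi\Theta(d_i)\sigma(a_i)$. This proves the general formula.

For a Möbius map of the unit sphere, $\Phi^*h=e^{2\sigma}h$ with
$$e^{-\sigma(x)}=\cosh s+(x\cdot e)\sinh s\tag{5.2}$$
for some $s\in\mathbb R$ and unit vector $e$. Every pair $(s,e)$ occurs.

The spherical Hessian of (5.2) is a multiple of $h$. Hence so is $\nabla^2\sigma-d\sigma\otimes d\sigma=-e^\sigma\nabla^2e^{-\sigma}$, and its contraction with the traceless tensor $S$ vanishes. Direct integration gives
$$\int|\nabla\sigma|^2=8\pi(s\coth s-1)=-2\int\sigma .$$
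This proves (1.2). ∎

## 6. Proof of Theorem 5

### 6.1 The shape for all elastic constants

We have $\Theta(1)=K_-$ and $\Theta(\frac12)=\frac12(\lambda-g)<\frac12K_-$. So $\Delta(q)>0$ in both cases.

Möbius maps preserve $\mathcal V$. Differentiating (1.2) along (5.2) at $s=0$, minimality gives $\sum a_i\cdot e=0$ for every $e$. Thus
$$\sum a_i=0 .$$
Two such points are antipodal.

For four points, $|a_1+a_4|=|a_2+a_3|$ gives $a_1\cdot a_4=a_2\cdot a_3$. Hence
$$(a_1+a_2)\cdot(a_1+a_3)=a_1\cdot\sum a_i=0.$$
By symmetry, the three vectors $\frac12(a_1+a_j)$, $j=2,3,4$, are mutually orthogonal. They sum to $a_1$, so coordinates along them give (1.3). This proves part 1.

### 6.2 A lower bound with explicit dependence on $K$

Let $p=2$. Rotating $n$ by a right angle exchanges $K_1$ and $K_3$. After scaling the energy, we may therefore take $K_1=1$ and $K_3=K$. All constants below are independent of $K$.

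For $d=\frac12$ we have $0<\lambda<1$, and so
$$0<1+v\le1/A,\qquad0\le P_1\le\log K,\qquad\Theta<\tfrac12.\tag{6.1}$$
In (2.6), it follows that $|\mathrm{Err}|\le CKe^t(1+X)$.

Let $n\in\mathcal V$. Consider a defect-free annulus $B_R\setminus B_r$ with $R\le c/K$ that surrounds $l$ defects. Integrate (2.3) and absorb Err into $X$:
$$\frac12\int_{B_R\setminus B_r}F\ge\pi\big(l\Theta+(l-1)g\big)\log\frac Rr-\pi\log K-CKR .$$

Grow balls about the four defects from time $r$ to time $\rho\le c/(4K)$. Let $\Omega_\rho$ be the complement of the final balls, whose radii sum to $4\rho$. At most seven annuli occur. Using (3.5) and letting $r\to0$ gives
$$\mathbb W(n)\ge\frac12\int_{\Omega_\rho}F-4\pi\Theta\log\frac1\rho+\pi g\log_+\frac\rho\delta-7\pi\log K-CK\rho,\tag{6.2}$$
where $\delta$ is the minimal distance between the defects.

### 6.3 Large anisotropy

Let $K\ge2$ and $\rho=c/(4K)$.

**A competitor.** We show that $\min_{\mathcal V}\mathbb W\le C\log K$.

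Start from the cut-and-rotate field $n_*$ of [SBX]. In the northern hemisphere it follows the great circles through $\pm e_1$. In the southern hemisphere it follows those through $\pm e_2$. It is locally Lipschitz away from four ½-defects on the equator. It has no bend, and its splay is at most $C$ divided by the distance to the defects. So its energy outside the four $\rho$-balls is at most $C\log K$.

Near each defect, choose $\varphi\in[-\pi,\pi]$ so that $\varphi=0$ points perpendicularly into the hemisphere in which $n_*$ is smooth at that point. Then the angle $\psi_*$ of $n_*$ agrees with
$$\psi_0(\varphi)=\min\{\pi,\max\{0,\tfrac\pi2-\varphi\}\}$$
up to $O(e^t)$, together with its first derivatives in $(t,\varphi)$.

Let $\psi_K$ be the homogeneous profile with $\psi_K(0)=\pi/2$. We claim that
$$|\psi_K-\psi_0|\le CK^{-1/2}.\tag{6.3}$$
By symmetry it suffices to consider $0\le\varphi\le\pi$. There $\psi_K\ge0$ and $\psi_K'\ge-1$, so $\psi_K\ge\psi_0$.

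While $\psi_K\ge K^{-1/2}$, we have $|v|\ge c$, and (6.1) gives
$$\frac{d(\varphi+\psi_K)}{|d\psi_K|}=\frac{1+v}{|v|}\le\frac C{K\psi_K^2}.$$
Integrating gives $\psi_K\le\frac\pi2-\varphi+CK^{-1/2}$ in this range. In the remaining range $\psi_K\le K^{-1/2}$. This proves (6.3).

Use $\psi_K$ in $B_{\rho/2}$, and interpolate linearly in $t$ between $\psi_K$ and $\psi_*$ on $B_\rho\setminus B_{\rho/2}$. On this annulus:

- $|\theta_t|\le CK^{-1/2}$;
- $\psi$ is within $CK^{-1/2}$ of both $\psi_0$ and $\psi_K$;
- $|\theta_\varphi|\le(1+\psi_0')+(1+\psi_K')+C/K\le C$.

Moreover,
$$(1+\psi_0')\sin\psi_0=0,\qquad(1+\psi_K')|\sin\psi_K|\le\frac{|\sin\psi_K|}{A(\psi_K)}\le CK^{-1/2}.$$
Thus $|\theta_t\cos\psi+\theta_\varphi\sin\psi|\le CK^{-1/2}$, and the interpolation costs $O(1)$.

The homogeneous part in $B_{\rho/2}\setminus B_r$ costs at most $\pi\Theta\log\frac{\rho}{2r}+CK\rho$. Hence $\min_{\mathcal V}\mathbb W\le C\log K$.

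For a minimizer, (6.2) now gives $K\int_{\Omega_\rho}(\operatorname{curl}n)^2\le C\log K$. Therefore
$$\int_{\Omega_\rho}|\operatorname{curl}n|\le C\sqrt{(\log K)/K}.\tag{6.4}$$

**Bend controls the distance to a great circle.** We show that
$$c\,b_3\le\int_{\Omega_\rho}|\operatorname{curl}n|+C\rho.\tag{6.5}$$
By approximation we may take $n$ smooth on $\Omega_\rho$, with the same charges around the holes.

Consider the map $x\mapsto\pm m(x)=\pm x\times n(x)$ from $\Omega_\rho$ to $\mathbb{RP}^2$. Differentiating in $\mathbb R^3$,
$$\partial_nm=(\operatorname{div}m)\,n,\qquad\partial_mm=-x-(\operatorname{div}n)\,n .$$
So the Jacobian of this map has modulus $|\operatorname{curl}n|$, and its image has area at most $\int_{\Omega_\rho}|\operatorname{curl}n|$.

Suppose that $\pm w$ is not in the image and that the great circle $w^\perp$ avoids the holes. Then $n$ is nowhere tangent to this circle. By Poincaré–Hopf, each hemisphere carries total charge $1$, that is, exactly two defects.

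The poles of the great circles that meet a hole have area at most $C\rho$. Hence the poles of the circles that split the defects unevenly have area at most the right side of (6.5).

On the other hand, take $w$ parallel to $(s,t,1)$ with
$$1\le t\le2,\qquad|b_1s-b_2t|<b_3 .$$
Its scalar products with the four points (1.3) have signs $+,-,-,-$. These $(s,t)$ lie in $[0,3]\times[1,2]$ and fill an area $2b_3/b_1\ge2b_3$. This proves (6.5).

Together, (6.4) and (6.5) prove part 2.

### 6.4 Small anisotropy

Write $\mathbb W_K$ to show the dependence on $K$.

**The case $K=1$.** We recall the classical computation [LP]. Here $F=|Y|^2$. Given four distinct points $a_i$, put $\phi=\frac12\sum\log|x-a_i|$, so that $\operatorname{div}\nabla\phi=\pi\sum\delta_{a_i}-1$. Integrating the corresponding connection form gives a line field $n_0$ with these defects and $Y=\nabla\phi$.

Any other field with the same defects is $n_0$ rotated by a single-valued angle $\beta$. The cross term $\nabla\phi\cdot\nabla^\perp\beta$ integrates to zero over regions bounded by level curves of $\phi$, and these curves are asymptotically circular near the defects. Green's formula then gives
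$$\mathbb W_1(n)=-\frac\pi2\sum_{i<j}\log|a_i-a_j|+\text{const}+\frac12\int|\nabla\beta|^2 .$$

For (1.3), the product of the six distances is $64\prod(1-b_j^2)$. Since $\sum b_j^2=1$, it is maximal only when $b_1=b_2=b_3$. So minimizers of $\mathbb W_1$ have their defects at a regular tetrahedron.

**Passing to the limit.** As $K\to1$, we have $\lambda\to\frac34$, $\Theta\to\frac14$, $g\to\frac14$, and $\psi_K\to\psi_1$ in $C^1$.

By (4.3), there are near-minimizers of $\mathbb W_1$ that are homogeneous in small balls about their defects. In these balls, interpolate to the profile $\psi_K$ across one dyadic annulus. Using (2.6), this gives
$$\limsup_{K\to1}\ \min\mathbb W_K\le\min\mathbb W_1 .$$

Let $n_K$ minimize $\mathbb W_K$. By (6.2) with fixed $\rho$, the defects stay uniformly apart, and $n_K$ is bounded in $H^1$ away from them. A subsequence converges weakly, with converging defects, to a unit field $n$. Charges are preserved because $u\times du$ converges weakly, so $n\in\mathcal V$.

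Passing to the limit in (6.2), for each small $\rho$,
$$\frac12\int_{S^2\setminus\bigcup B_\rho(a_i)}|Dn|^2-\pi\log\frac1\rho\le\min\mathbb W_1+C\rho .$$
Letting $\rho\to0$ shows that $n$ minimizes $\mathbb W_1$. Its defects therefore form a regular tetrahedron. This proves part 3. ∎
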